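# Whittaker coefficients of metaplectic Eisenstein series for all parabolic subgroups, and the twisted Eisenstein conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute every nondegenerate Whittaker coefficient of an Eisenstein series induced from any parabolic subgroup of an $n$-fold cover of a split reductive group. The ground field is any global field containing the $n$-th roots of unity. The answer is a multiple Dirichlet series in the Fourier coefficients of the inducing form, with twisted multiplicative weights given in closed form. For the Borel subgroup this proves the Eisenstein conjecture for all root systems, degrees and twists, and shows that every Weyl group multiple Dirichlet series occurs.

## 1. Introduction

The Eisenstein conjecture [BBCFH, BBF1] predicts that the Weyl group multiple Dirichlet series $Z(s;m,\Psi)$ are Whittaker coefficients of metaplectic Borel Eisenstein series. Here $m$ is the twisting parameter. Chinta and Gunnells [CG] constructed these series for all root systems.

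**Previous results.** The best results known to me are stated for number fields containing the $2n$-th roots of unity.

- Brubaker, Bump and Friedberg [BBF2] proved the conjecture in type $A$. Friedberg and Zhang [FZ] treated odd orthogonal groups.
- Chen [Ch] treated general root systems, for the Borel subgroup of a simply connected group and $m=(1,\dots,1)$. The November 2024 version, which is the one I compare with, assumes that the metaplectic dual root datum is adjoint. This excludes, for example, $SL_{r+1}$ whenever $\gcd(n,r+1)>1$.
- Brubaker and Friedberg [BF] treated cominuscule maximal parabolics, and chains of these. Such parabolics do not exist in types $E_8,F_4,G_2$. Their formula involves exponential sums that are evaluated only in part, and they remark that the Chinta–Gunnells method "seems restricted to the Borel case".

**New results.**

1. Theorem A gives an explicit formula for every parabolic subgroup, every twist and arbitrary inducing data. It applies to all Brylinski–Deligne covers of split reductive groups over global fields, including function fields and fields with real places.
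2. Theorem B proves the twisted Eisenstein conjecture with no adjointness hypothesis and without the $2n$-th roots of unity. It includes the converse: every $\Psi$ occurs. Chen's theorem is a special case of part (a).
3. Theorem C gives the meromorphic continuation of the resulting Dirichlet series attached to cusp forms on any Levi subgroup.
4. Proposition 1(c) bounds the support of the local weights for every parabolic. Cancellation of this kind was proved in [BF] for $GL_2\times GL_2\subset GL_4$ and expected for cominuscule parabolics. For the Borel case see [Fr].

The main new step is Proposition 6. It evaluates the parabolic exponential sums by testing them on a universal principal series and inverting the Chinta–Gunnells average of the Levi subgroup.

The local Borel formula (Proposition 4) is essentially known [CO, Mc, PP, CGP]; see also [GGK]. I reprove it, following the strategy of [PP] and [CGP], to track the signs that appear without the $2n$-th roots of unity. Treating the bad places together follows [BBF2]. Deriving twisted multiplicativity from the torus cocycle follows [Ch].

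## 2. Statements

### 2.1. Covers

Let $k$ be a global field containing $n$ distinct $n$-th roots of unity, and identify $\mu_n$ with a subgroup of $\mathbb C^\times$. Normalize the Hilbert symbols so that $(u,\varpi)_v\equiv u^{(q-1)/n}$ at tame places. Fix a nontrivial character $\psi$ of $k\backslash\mathbb A$.

Let $G$ be a split connected reductive group with Borel subgroup $B=TU$ and opposite unipotent group $\bar U$. Let $\Phi^+$ be the positive roots, $\rho$ their half sum, and $\alpha_1,\dots,\alpha_r$ the simple roots. Let $w_i\in W$ be the simple reflections, and fix a pinning $x_{\pm i}$. Put $Y=\bigoplus\mathbb Z\alpha_i^\vee$ and $Y^+=\sum\mathbb Z_{\ge0}\alpha_i^\vee$.

Let $Q$ be a $W$-invariant integer-valued quadratic form on $Y$. Put $Q_i=Q(\alpha_i^\vee)$ and $Q_{ij}=Q_i\langle\alpha_i,\alpha_j^\vee\rangle=Q_{ji}$.

Let $\tilde G(\mathbb A)$ be a central extension of $G(\mathbb A)$ by $\mu_n$, split over $G(k)$. We assume it is a restricted product of local topological extensions $\tilde G_v$ with their copies of $\mu_n$ identified. Root groups and unipotent radicals lift uniquely, hence compatibly with conjugation and with the splitting of $G(k)$ [MW, Appendix I]. In $\tilde G_v$ put
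$$\tilde w_i(a)=x_i(a)x_{-i}(-1/a)x_i(a),\qquad h_i(a)=\tilde w_i(a)\tilde w_i(1)^{-1}.$$
Our only further assumption is the Steinberg relations
$$h_i(a)h_i(b)=(b,a)_v^{Q_i}h_i(ab),\qquad h_i(a)h_j(b)=(b,a)_v^{Q_{ij}}h_j(b)h_i(a).$$
They hold for Matsumoto's covers and for all covers of [BD]. The opposite convention for symbols amounts to replacing $Q$ by $-Q$. A function $f$ is *genuine* if $f(\zeta g)=\zeta f(g)$ for $\zeta\in\mu_n$.

For $A,C\in(k_v^\times)^r$ put $t_v(C)=h_1(C_1)\cdots h_r(C_r)$. The relations give
$$t_v(C)t_v(A)=\{A,C\}_v\,t_v(AC),\qquad \{A,C\}_v=\prod_i(A_i,C_i)_v^{Q_i}\prod_{i<j}(A_i,C_j)_v^{Q_{ij}}.\tag{1}$$

Let $S$ be a nonempty finite set of places, containing the archimedean ones, whose ring $\mathfrak o$ of $S$-integers is principal. For $v\notin S$ we require that $n\in\mathcal O_v^\times$, that $\psi_v$ has conductor $\mathcal O_v$, and that $G(\mathcal O_v)$ has a lift $K_v$, the one defining the restricted product. Since $\mathcal O_v$ is $n$-divisible, $K_v$ contains the integral root groups. Hence it contains $t_v(A)$ for tuples $A$ of units.

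A subscript $S$ denotes a product over $v\in S$, and a superscript $S$ a product over $v\notin S$. For coprime $a,c\in\mathfrak o$ put $\left(\frac ac\right)=\prod_{v\notin S,\,v\mid c}(a,c)_v$.

Fix $J\subset\{1,\dots,r\}$. Let $P=MN$ be the standard parabolic whose Levi subgroup has simple roots $\alpha_j$, $j\in J$. Then $\bar U=\bar U_M\bar N$. Define $W_J$, $Y_J$, $Y_J^+$, $\Phi_M^+$ and $\rho_M$ in the obvious way.

Fix $m\in(\mathfrak o\setminus0)^r$, and let $\psi_m$ be the character of $\bar U(\mathbb A)$ with $\psi_m(x_{-i}(y))=\psi(m_iy)$. Adelic quotients $[V]=V(k)\backslash V(\mathbb A)$ of unipotent groups have volume one, as do the groups $V(\mathcal O_v)$ for $v\notin S$. This fixes the measure on $V(k_S)$.

### 2.2. The weights

Fix $v\notin S$, with uniformizer $\varpi$ and residue cardinality $q$, and put $\tau=q^{-1}$. Write $m_i=a_i\varpi^{l_i}$ with $a_i$ a unit. For $\beta=\sum\beta_i\alpha_i^\vee$ put $\varpi^\beta=(\varpi^{\beta_i})_i$ and $t_\beta=t_v(\varpi^\beta)$.

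Let $\mathcal A$ be the $\mathbb C$-algebra with basis $z^\beta$ ($\beta\in Y$) and product
$$z^\beta z^\eta=\{\varpi^\eta,\varpi^\beta\}_v\,z^{\beta+\eta}.$$
The factor is a power of $\varepsilon=(\varpi,\varpi)_v=(-1,\varpi)_v=\pm1$. It is trivial if $2n\mid q-1$.

Put $n_\alpha=n/\gcd(n,Q(\alpha^\vee))$, $n_i=n_{\alpha_i}$ and $Y_0=\bigoplus\mathbb Zn_i\alpha_i^\vee$. Since $n\mid n_jQ_{ij}$, we have $\langle\alpha_i,Y_0\rangle\subset n_i\mathbb Z$. So $Y_0$ is $W$-stable and contains every $n_\alpha\alpha^\vee$. For the same reason the factor above is $1$ if $\beta$ or $\eta$ lies in $Y_0$.

Thus $\mathbb C[Y_0]$ is central in $\mathcal A$. Let $L$ be its fraction field and $\mathcal A_L=\mathcal A\otimes_{\mathbb C[Y_0]}L$. Put
$$X_\alpha=z^{n_\alpha\alpha^\vee},\qquad c_\alpha=\frac{1-\tau X_\alpha}{1-X_\alpha},\qquad \gamma_i(d)=\int_{\mathcal O_v^\times}(u,\varpi)_v^{dQ_i}\psi_v(a_iu/\varpi)\,du,$$
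and abbreviate $X_i=X_{\alpha_i}$, $c_i=c_{\alpha_i}$.

Define $\theta\in Y\otimes\mathbb Q$ by $\langle\alpha_i,\theta\rangle=l_i+1$, and put $d_i(\beta)=\langle\alpha_i,\theta-\beta\rangle$. Call $\beta$ *$J$-admissible* if $d_j(\beta)\ge1$ for all $j\in J$. With $d=d_i(\beta)$, set
$$\sigma_iz^\beta=\frac{(1-X_i)\gamma_i(d)\,z^\beta z^{d\alpha_i^\vee}-(1-\tau)X_i^{\lceil d/n_i\rceil}z^\beta}{1-\tau X_i}.\tag{2}$$
By Proposition 1(a) below, this defines an action $w\mapsto\sigma_w$ of $W$ on $\mathcal A_L$. For $J$-admissible $\beta$ define
$$\boxed{H_v^P(\varpi^\beta;m)=q^{\langle\rho-2\rho_M,\beta\rangle}\,[z^\beta]\Big(\prod_{\alpha\in\Phi^+\setminus\Phi_M^+}c_\alpha\ \sum_{w\in W}\sigma_w(1)\Big).}\tag{3}$$
Here $[z^\beta]$ is the coefficient after expanding denominators as geometric series in the $X_\alpha$, $\alpha>0$. For other $\beta$ put $H_v^P(\varpi^\beta;m)=0$.

For a tuple $A$ of units put $H_v^P(A\varpi^\beta;m)=\{A,\varpi^\beta\}_vH_v^P(\varpi^\beta;m)$. Finally, for $C\in(\mathfrak o\setminus0)^r$ put
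$$H^P(C;m)=\prod_{v\notin S}H_v^P(C;m).$$

**Proposition 1.**

(a) Formula (2) extends to an action of $W$ on $\mathcal A_L$ with $\sigma_w(bx)=w(b)\sigma_w(x)$ for $b\in L$.

(b) We have $H_v^P(1;m)=1$. If $\prod C_i$ is coprime to $\prod C_i'$ and to $\prod m_i'$, then
$$H^P(CC';m)=H^P(C;m)H^P(C';m)\prod_i\Big(\frac{C_i}{C_i'}\Big)^{Q_i}\Big(\frac{C_i'}{C_i}\Big)^{Q_i}\prod_{i<j}\Big(\frac{C_i}{C_j'}\Big)^{Q_{ij}}\Big(\frac{C_i'}{C_j}\Big)^{Q_{ij}},$$
$$H^P(C;mm')=H^P(C;m)\prod_i\Big(\frac{m_i'}{C_i}\Big)^{-Q_i}.$$

(c) $H_v^P(\varpi^\beta;m)=0$ unless $\theta-\beta$ lies in the convex hull of $W\theta$.

Suppose $\mu_{2n}\subset k$ and $Q=1$ on short coroots. Then $-X_i^{-1}\sigma_i$ is the operator of [CG, §3] for the coroot system, with $z^{\alpha_i^\vee}=qx_i$ and additive character $\psi_S^{-1}$. By (b), $H^B$ is therefore the Chinta–Gunnells coefficient.

### 2.3. The theorems

Let $\omega_i$ be the fundamental weights, taken in the rational span of the roots. Choose a maximal compact subgroup of $G(\mathbb A)$ in good position, with components $G(\mathcal O_v)$ outside $S$. For $s=(s_i)_{i\notin J}$ put
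$$\|g\|^s=\prod_{i\notin J}|\omega_i(x)|^{s_i},$$
where $x$ is the $M$-component of $g$ in the Iwasawa decomposition. Also put
$$|C|^{-s}=\prod_{i\notin J}\#(\mathfrak o/C_i)^{-s_i},\qquad m(C)_j=m_j\prod_iC_i^{-\langle\alpha_j,\alpha_i^\vee\rangle}.$$
All sums over $C$ run over $((\mathfrak o\setminus0)/\mathfrak o^\times)^r$, omitting terms with $H^P(C;m)=0$.

Let $f$ be a continuous genuine function on $N(\mathbb A)M(k)\backslash\tilde G(\mathbb A)/K^S$. Put
$$E(f,s,g)=\sum_{\delta\in P(k)\backslash G(k)}f(\delta g)\|\delta g\|^s,\qquad E_m(f,s,g)=\int_{[\bar U]}E(f,s,ug)\psi_m(u)^{-1}du.$$
For $m'\in(k^\times)^r$ let
$$f_{m'}(g)=\int_{[\bar U_M]}f(ug)\psi_{m'}(u)^{-1}du.$$
We use the same notation for functions on $\tilde M(\mathbb A)$.

**Theorem A.** Suppose $E(f,s,\cdot)$ converges absolutely and locally uniformly. Then for $g\in\tilde G_S$,
$$E_m(f,s,g)=\sum_CH^P(C;m)\,\Psi(C)\,|C|^{-s},$$
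where the sum converges absolutely and
$$\Psi(C)=\int_{\bar N(k_S)}f_{m(C)}\big(t_S(C)^{-1}\bar\nu g\big)\,\|\bar\nu g\|^s\,\psi_m(\bar\nu)^{-1}d\bar\nu.\tag{4}$$

By Godement's criterion, the hypothesis holds if $f$ is bounded and $\operatorname{Re}s_i>\langle2\rho-2\rho_M,\alpha_i^\vee\rangle$. By enlarging $S$, the theorem covers every $g\in\tilde G(\mathbb A)$ and every $m\in(k^\times)^r$.

Let $\Omega=\mathfrak o^\times k_S^{\times n}$. Let $\mathcal M$ be the finite-dimensional space of functions $\Psi$ on $(k_S^\times)^r$ such that $\Psi(AC)=\{A,C\}_S\Psi(C)$ for $A\in\Omega^r$. The *Weyl group multiple Dirichlet series* are
$$Z(s;m,\Psi)=\sum_CH^B(C;m)\Psi(C)|C|^{-s},\qquad\Psi\in\mathcal M.$$

**Theorem B.** Let $G$ be simply connected, $P=B$, and $\operatorname{Re}s_i>2$.

(a) If $f$ is invariant under the central subgroup $t_S((k_S^{\times n})^r)$, then the function (4) lies in $\mathcal M$, and $E_m(f,s,g)=Z(s;m,\Psi)$.

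(b) Conversely, for every $\Psi\in\mathcal M$ there is a family $f_s$ of smooth functions as in (a), entire in $s$, with $E_m(f_s,s,1)=Z(s;m,\Psi)$.

(c) Every $Z(s;m,\Psi)$ continues meromorphically to $\mathbb C^r$.

After the substitution $g\mapsto g^{-1}$, the inducing function of [Ch] has the form $f\|\cdot\|^s$ with $f$ as in (a). The index appearing in Chen's formula is absorbed in $\Psi$.

**Theorem C.** Let $G$ and $P$ be arbitrary. Let $\phi$ be a smooth vector in an irreducible genuine unitary cuspidal representation of $\tilde M(\mathbb A)$, fixed by $K^S\cap\tilde M(\mathbb A)$. Then
$$D(s,\phi;m)=\sum_CH^P(C;m)\,\phi_{m(C)}\big(t_S(C)^{-1}\big)\,|C|^{-s}$$
converges absolutely for large $\operatorname{Re}s_i$, is a Whittaker coefficient of an Eisenstein series, and continues meromorphically to all $s$.

## 3. Rank one operators

Put $\mathcal T_i=c_i(1+\sigma_i)-1$. With $d=d_i(\beta)$, formula (2) gives
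$$\mathcal T_iz^\beta=(1-\tau)\frac{X_i-X_i^{\lceil d/n_i\rceil}}{1-X_i}z^\beta+\gamma_i(d)\,z^\beta z^{d\alpha_i^\vee}.\tag{5}$$
This lies in $\mathcal A$ and is supported on the segment from $\beta$ to $\beta+d\alpha_i^\vee$.

**Lemma 2.** The operator $\sigma_i$ extends to a $w_i$-semilinear involution of $\mathcal A_L$. Moreover $\mathcal T_i(\mathcal T_i+1-\tau)=\tau$, and $\mathcal T_iz^\beta=-z^\beta$ if $d_i(\beta)=0$.

*Proof.* Adding $\eta\in Y_0$ to $\beta$ lowers $d$ by $\langle\alpha_i,\eta\rangle\in n_i\mathbb Z$. This multiplies (2) by $z^{w_i\eta}$, which proves semilinearity.

Write $X=X_i$, $a=z^\beta$ and $b=z^\beta z^{d\alpha_i^\vee}$. Note that $d_i(\beta+d\alpha_i^\vee)=-d$.

If $n_i\mid d$, then $\gamma_i(d)=-\tau$, and (2) gives $\sigma_ia=-b$ and $\sigma_ib=-a$. This also proves the last assertion.

If $n_i\nmid d$, then $\gamma_i(d)\gamma_i(-d)=\varepsilon^{dQ_i}\tau$ and $bz^{-d\alpha_i^\vee}=\varepsilon^{dQ_i}a$. With $p=\lceil d/n_i\rceil$,
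$$(1-\tau X)\sigma_ia=(1-X)\gamma_i(d)b-(1-\tau)X^pa,$$
$$(1-\tau X)\sigma_ib=(1-X)\gamma_i(-d)\varepsilon^{dQ_i}a-(1-\tau)X^{1-p}b.$$
Apply $\sigma_i$ to the first identity and substitute both. The terms in $b$ cancel, leaving
$$(1-\tau X)(1-\tau X^{-1})\sigma_i^2a=\big(\tau(1-X)(1-X^{-1})+(1-\tau)^2\big)a.$$
The two scalar factors are equal, so $\sigma_i^2=1$.

Finally $c_i+w_i(c_i)=1+\tau$, so $(1+\mathcal T_i)^2=(1+\tau)(1+\mathcal T_i)$. This is the quadratic relation. ∎

## 4. Local integrals

Fix $v\notin S$ and drop it from the notation; groups denote their $k_v$-points. All integrals below are over unipotent groups. We may therefore pull back to the simply connected cover of the derived group, and we assume in this section that $G$ is simply connected.

### 4.1. Iwasawa cells

The set $\bar U_\beta=\bar U\cap\mu_nUt_\beta K$ is a union of cosets of $\bar U(\mathcal O)$. The Gindikin–Karpelevich formula for the linear group [Ca, Theorem 3.1] says
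$$\sum_\beta\operatorname{vol}(\bar U_\beta)q^{-\langle\rho,\beta\rangle}e^\beta=\prod_{\alpha>0}\frac{1-\tau e^{\alpha^\vee}}{1-e^{\alpha^\vee}}.$$
Hence $\bar U_\beta$ is compact, it is empty unless $\beta\in Y^+$, and $\bar U_0=\bar U(\mathcal O)$.

Since $N\bar U_MT$ is a Borel subgroup, the open sets $\mathcal C_\beta^J=\mu_nN\bar U_Mt_\beta K$ partition $\tilde G$. Put $\bar N_\beta=\bar N\cap\mathcal C^J_\beta$. If $\bar\nu\in\bar N_\beta$, then $u\bar\nu\in\bar U_\beta$ for some $u\in\bar U_M$. This gives the first of two finiteness facts.

**(F1)** $\bar N_\beta$ is compact, it is empty unless $\beta\in Y^+$, and $\bar N_0=\bar N(\mathcal O)$.

**(F2)** For fixed $\beta$, each coset of $Y_J$ contains only finitely many $\eta\in\beta+Y^+$ with $d_j(\eta)\ge0$ for all $j\in J$.

Fact (F2) holds because these inequalities bound $\langle\rho_M,\eta\rangle$ from above.

Define $\varphi:\tilde G\to\mathcal A$ by
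$$\varphi(\zeta ut_\beta\kappa)=\zeta q^{-\langle\rho,\beta\rangle}z^\beta\qquad(\zeta\in\mu_n,\ u\in U,\ \kappa\in K).$$
This is well defined because $U(\mathcal O)\subset K$. By (1), $\varphi(t_\beta g)=\varphi(t_\beta)\varphi(g)$.

Let $I\subset K$ be the Iwahori subgroup containing $\bar U(\mathcal O)$. Let $\varphi_w$ equal $\varphi$ on $\tilde BwI$ and $0$ elsewhere, so that $\varphi=\sum_w\varphi_w$. For $\chi=\varphi$ or $\varphi_w$ put
$$\mathcal W_J(\chi,g)=\int_{\bar U_M}\chi(ug)\psi_m(u)^{-1}du.$$
The integral is taken coefficient by coefficient. Each coefficient of the integrand is locally constant and compactly supported.

### 4.2. The Borel formula

**Lemma 3.** If $w_iw>w$, then $\mathcal W_{\{i\}}(\varphi_{w_iw},g)=\mathcal T_i\mathcal W_{\{i\}}(\varphi_w,g)$ for all $g$. For $g\in\mathcal C_\eta^{\{i\}}$ both integrals have finite support in $\eta+\mathbb Z\alpha_i^\vee$, and they vanish if $d_i(\eta)<0$.

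*Proof.* Use equivariance and the Iwasawa–Bruhat decomposition for the Borel subgroup $w_iBw_i$. We may assume $g=t_\eta\kappa$, where $\kappa\in K$ represents an element of $W$. Both integrals vanish unless this element is $w$ or $w_iw$.

Put $d=d_i(\eta)$ and conjugate the integration variable by $t_\eta$. Up to a common power of $q$, the integrals become
$$\int_{k_v}z^\eta\,\chi(x_{-i}(-y)\kappa)\,\psi(a_i\varpi^{d-1}y)\,dy,\qquad\chi=\varphi_w,\ \varphi_{w_iw}.$$
By the definition of $h_i$,
$$x_{-i}(-y)=x_i(-1/y)\,h_i(1/y)\,\tilde w_i(1)\,x_i(-1/y).$$
Since $w^{-1}\alpha_i>0$, this locates $x_{-i}(-y)\kappa$ as follows.

- If $\kappa$ represents $w$, it lies in the cell of $w$ for $|y|\le1$ and in the cell of $w_iw$ for $|y|>1$.
- If $\kappa$ represents $w_iw$, it lies in the cell of $w$ for $|y|\ge1$ and in the cell of $w_iw$ for $|y|<1$.

The region $|y|<1$ contributes $\tau z^\eta$ if $d\ge0$, and $0$ otherwise.

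For $y=u\varpi^{-b}$ with $u$ a unit and $b\ge0$, we have $h_i(1/y)=(u,\varpi)^{bQ_i}h_i(\varpi^b)h_i(1/u)$. So the shell $|y|=q^b$ contributes
$$z^\eta z^{b\alpha_i^\vee}\int_{\mathcal O^\times}(u,\varpi)^{bQ_i}\psi(a_iu\varpi^{d-1-b})\,du.$$
For $b<d$ this integral is $1-\tau$ if $n_i\mid b$, and $0$ otherwise. It is $\gamma_i(d)$ for $b=d$, and $0$ for $b>d$. By (5), the region $|y|>1$ therefore contributes $\mathcal T_iz^\eta$ if $d\ge1$, and $0$ otherwise.

The pair of integrals for $(\varphi_w,\varphi_{w_iw})$ is thus:

| $\kappa$ represents | $d\ge1$ | $d=0$ | $d<0$ |
|---|---|---|---|
| $w$ | $(z^\eta,\ \mathcal T_iz^\eta)$ | $(0,0)$ | $(0,0)$ |
| $w_iw$ | $((\mathcal T_i+1-\tau)z^\eta,\ \tau z^\eta)$ | $(-\tau z^\eta,\ \tau z^\eta)$ | $(0,0)$ |

By Lemma 2, in every case $\mathcal T_i$ sends the first entry to the second. ∎

Put $\Delta_J=\prod_{\alpha\in\Phi_M^+}c_\alpha$ and $\Phi(w)=\{\alpha>0:w^{-1}\alpha<0\}$.

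**Proposition 4.** The $\mathcal T_i$ and the $\sigma_i$ satisfy the braid relations. For $J$-admissible $\beta$,
$$q^{\langle\rho-2\rho_M,\beta\rangle}\mathcal W_J(\varphi,t_\beta)=\sum_{w\in W_J}\mathcal T_wz^\beta=\Delta_J\sum_{w\in W_J}\sigma_wz^\beta.\tag{6}$$

*Proof.* **Recursion.** We have $\bar U\cap\tilde BI=\bar U(\mathcal O)$. Admissibility makes $\psi_m$ trivial on $t_\beta\bar U_M(\mathcal O)t_\beta^{-1}$. Hence
$$\mathcal W_J(\varphi_1,t_\beta)=q^{\langle2\rho_M-\rho,\beta\rangle}z^\beta.$$

For $i\in J$ write $\bar U_M=x_{-i}(k_v)V$, where $V$ is the product of the other root groups. Integrate Lemma 3 at $g=ut_\beta$ over $u\in V$ against $\psi_m^{-1}$. By (F1) and (F2) for $\{i\}$, the part of this integral supported on any one coset of $\mathbb Z\alpha_i^\vee$ is a finite sum. Since $\mathcal T_i$ preserves these cosets, it commutes with the integral.

By induction, for every reduced word $w=w_{i_1}\cdots w_{i_p}$ in $W_J$,
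$$q^{\langle\rho-2\rho_M,\beta\rangle}\mathcal W_J(\varphi_w,t_\beta)=\mathcal T_{i_1}\cdots\mathcal T_{i_p}z^\beta.\tag{7}$$
For $w\notin W_J$ the integral vanishes, since $M\subset BW_JI$.

**Independence.** Suppose $A_y$ is $y$-semilinear for each $y\in W$, and $\sum A_y$ kills every $z^\beta$ with all $d_i(\beta)\ge1$. We claim that each $A_y$ is zero. Choose $\eta\in Y_0$ with all $\langle\alpha_i,\eta\rangle<0$. For any $\beta$ and all large $p$,
$$\sum_y(z^{y\eta})^pA_yz^\beta=0.$$
The $z^{y\eta}$ are distinct nonzero elements of $L$, so Vandermonde's determinant proves the claim.

**Braid relations.** Expand $\mathcal T_{i_1}\cdots\mathcal T_{i_p}$ using $\mathcal T_i=(c_i-1)+c_i\sigma_i$. The result is a sum of semilinear operators, whose $w$-semilinear part is
$$\Big(\prod_{\alpha\in\Phi(w)}c_\alpha\Big)\sigma_{i_1}\cdots\sigma_{i_p}.$$
By (7) for $J=\{1,\dots,r\}$ and the independence claim, neither the product nor this part depends on the reduced word. This proves the braid relations and the first equality in (6). With Lemma 2 it proves Proposition 1(a).

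**Symmetrization.** Write $\Delta_J^{-1}\sum_{W_J}\mathcal T_w=\sum_{W_J}b_w\sigma_w$ with $b_w\in L$. The coefficient of the longest element is $1$.

For $i\in J$, the sum $\sum_{W_J}\mathcal T_w$ has the left factor $1+\mathcal T_i=c_i(1+\sigma_i)$, and $c_i/\Delta_J$ is $w_i$-invariant. So $\sum b_w\sigma_w$ is unchanged by left multiplication by $\sigma_i$. Independence gives $b_{w_iw}=w_i(b_w)$. Hence all $b_w=1$. ∎

### 4.3. The parabolic formula

**Lemma 5.** Let $\beta$ be $J$-admissible and $1\ne w\in W_J$. The expansion of $\sigma_wz^\beta$ is supported in $\beta+Y_J^+$ and contains no $J$-admissible exponent.

*Proof.* Put $w\bullet\beta=\theta-w(\theta-\beta)$, so that $w_i\bullet\eta=\eta+d_i(\eta)\alpha_i^\vee$. Since $n_i\lceil d/n_i\rceil\ge d$, the numerator of $\sigma_iz^\eta$ in (2) is supported in $w_i\bullet\eta+\mathbb Z_{\ge0}\alpha_i^\vee$, for every $\eta$.

Let $\Gamma(w)=\sum_{\alpha\in\Phi(w)}\mathbb Z_{\ge0}\alpha^\vee$. If $w_iw>w$, then $\Phi(w_iw)=\{\alpha_i\}\cup w_i\Phi(w)$. Induction and semilinearity now show that
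$$\prod_{\alpha\in\Phi(w)}(1-\tau X_\alpha)\cdot\sigma_wz^\beta$$
lies in $\mathcal A$ and is supported in $w\bullet\beta+\Gamma(w)$. The expansion of $\sigma_wz^\beta$ is supported in the same set, which is contained in $\beta+Y_J^+$.

Suppose $\beta'=w\bullet\beta+\xi$ is $J$-admissible, with $\xi\in\Gamma(w)$. Then $\xi=w(\theta-\beta)-(\theta-\beta')$. For $\alpha\in\Phi(w)\subset\Phi_M^+$ we get
$$\langle\alpha,\xi\rangle=\langle w^{-1}\alpha,\theta-\beta\rangle-\langle\alpha,\theta-\beta'\rangle<0.$$
As $\Phi(w)$ is nonempty, $\xi\ne0$. But $\xi$ is a nonnegative combination of these $\alpha^\vee$. So $(\xi,\xi)<0$ for a $W$-invariant positive definite inner product, which is absurd. ∎

Let $\mathcal F$ be the space of functions $F:\tilde G\to\mathbb C$ such that
$$F(\zeta\nu ug\kappa)=\zeta\psi_m(u)F(g)\qquad(\zeta\in\mu_n,\ \nu\in N,\ u\in\bar U_M,\ \kappa\in K).$$
No Hecke eigenfunction property is assumed.

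**Proposition 6.** Let $C\in(k_v^\times)^r$ and $\beta=\sum\operatorname{ord}(C_i)\alpha_i^\vee$. For every $F\in\mathcal F$,
$$\int_{\bar N_\beta}F(\bar\nu)\psi_m(\bar\nu)^{-1}d\bar\nu=H_v^P(C;m)\,F(t_v(C)).$$

*Proof.* By (1), the right side is unchanged when $C$ is multiplied by units. So take $C=\varpi^\beta$.

For $j\in J$ and $y\in\mathcal O$,
$$F(t_\beta)=F(t_\beta x_{-j}(y))=\psi(a_j\varpi^{d_j(\beta)-1}y)F(t_\beta).$$
If $\beta$ is not $J$-admissible, $F$ therefore vanishes on $\mathcal C_\beta^J$, and both sides are zero.

In general, the restriction of $F$ to $\mathcal C^J_\beta$ is determined by $F(t_\beta)$. So the integral equals $q^{\langle\rho-2\rho_M,\beta\rangle}e_\beta F(t_\beta)$ for a constant $e_\beta$ independent of $F$. By (F1) we may take $e_\beta=0$ for $\beta\notin Y^+$.

Every coefficient of $g\mapsto\mathcal W_J(\varphi,g)$ lies in $\mathcal F$. Integrating over $\bar U=\bar U_M\bar N$ in stages gives
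$$\int_{\bar U}\varphi(u)\psi_m(u)^{-1}du=\sum_\beta\int_{\bar N_\beta}\mathcal W_J(\varphi,\bar\nu)\psi_m(\bar\nu)^{-1}d\bar\nu.$$
Apply (6) for $G$ on the left and for $M$ on the right:
$$\prod_{\alpha>0}c_\alpha\sum_{w\in W}\sigma_w(1)=\sum_{\beta\ J\text{-admissible}}e_\beta\,\Delta_J\sum_{w\in W_J}\sigma_wz^\beta.\tag{8}$$
This is an identity of formal series supported in $Y^+$. Divide by $\Delta_J$ and take the coefficient of a $J$-admissible $z^\beta$. By Lemma 5 the right side gives $e_\beta$. The left side gives the coefficient in (3). ∎

*Proof of Proposition 1(b).* Lemma 5 for $J=\{1,\dots,r\}$ and $\beta=0$ gives $H_v^P(1;m)=1$.

The pairing $\{\ ,\ \}_v$ is bimultiplicative and trivial on pairs of unit tuples. So $H_v^P(CC';m)=\{C',C\}_vH_v^P(C;m)$ if $v\mid\prod C_i$, and symmetrically if $v\mid\prod C_i'$. Multiplying over $v$ gives the first formula.

If $m'$ is a unit at $v$, replacing $m$ by $mm'$ multiplies $\gamma_i(d)$ by $(m_i',\varpi)^{-dQ_i}$. This conjugates each $\sigma_i$ by the $L$-linear automorphism
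$$z^\beta\mapsto\prod_j(m_j',\varpi)^{-\beta_jQ_j}z^\beta.$$
The second formula follows. ∎

*Proof of Proposition 1(c).* Let $\Pi$ be the set of $\beta$ with $\theta-\beta$ in the convex hull of $W\theta$. By (5), each $\mathcal T_i$ preserves the span of the $z^\beta$ with $\beta\in\Pi$. So by (6), the left side of (8) is supported in $\Pi$.

Suppose $\beta$ is $J$-admissible and $e_\beta\ne0$. Among the $J$-admissible $\beta_0\in\beta-Y_J^+$ with $e_{\beta_0}\ne0$, choose a minimal one. By Lemma 5 the coefficient of $z^{\beta_0}$ in (8) is $e_{\beta_0}$, so $\beta_0\in\Pi$.

Both $\theta-\beta_0$ and $\theta-\beta$ are dominant for $M$, and their difference lies in $Y_J^+$. Hence $\theta-\beta$ lies in the convex hull of $W_J(\theta-\beta_0)$, and $\beta\in\Pi$. ∎

**Example (the stable range).** Suppose $\varepsilon=1$, all $a_i=1$, and $n_\alpha\ge\langle\alpha,\theta\rangle$ for all $\alpha>0$. Define $\gamma_\alpha$ like $\gamma_i$, with $Q(\alpha^\vee)$ in place of $Q_i$. By (5), each $\mathcal T_w(1)$ is a multiple of $z^{\theta-w\theta}$. Factor $\sum_W\mathcal T_w$ along the cosets $W_Jw$ and apply (6) and Lemma 5. The nonzero weights occur exactly at $\beta=\theta-w\theta$ with $w$ minimal in $W_Jw$, and
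$$H_v^P(\varpi^\beta;m)=q^{\langle\rho-2\rho_M,\beta\rangle}\prod_{\alpha>0,\ w\alpha<0}\gamma_\alpha(\langle\alpha,\theta\rangle).$$
This extends the stable formula of [BBF1] to all parabolics.

## 5. Proof of Theorem A

Put $F=f\|\cdot\|^s$, so that $F_{m'}=f_{m'}\|\cdot\|^s$. The convergence hypothesis and the compactness of $[\bar U]$ justify all interchanges below.

**Unfolding.** We have $G(k)=\bigsqcup P(k)w\bar U(k)$, where $w$ runs over the elements with $w^{-1}\Phi_M^+\subset\Phi^+$. The coset of $w$ contributes
$$\int_{(\bar U\cap w^{-1}Pw)(k)\backslash\bar U(\mathbb A)}F(wug)\psi_m(u)^{-1}du.$$

If $w\ne1$, choose $i$ with $w\alpha_i<0$. The positive root $-w\alpha_i$ is not in $\Phi_M^+$, so $wx_{-i}(\mathbb A)w^{-1}\subset N(\mathbb A)$. Since $\psi_m$ is nontrivial on $x_{-i}(\mathbb A)$, the inner integral over $[\bar U\cap w^{-1}Pw]$ vanishes. Only $w=1$ remains, and
$$E_m(f,s,g)=\int_{\bar N(\mathbb A)}F_m(\bar\nu g)\psi_m(\bar\nu)^{-1}d\bar\nu.$$

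**Integration outside $S$.** By (F1), $\bar N(\mathbb A^S)$ is the disjoint union of the sets $\prod_{v\notin S}\bar N_{\beta_v}$, where $\beta_v\in Y^+$ is zero for almost all $v$. Since $\mathfrak o$ is principal, these families $(\beta_v)$ are exactly the valuations of the classes $C\in((\mathfrak o\setminus0)/\mathfrak o^\times)^r$.

As a function of its component at any $v\notin S$, $F_m$ lies in $\mathcal F$. Apply Proposition 6 successively at the finitely many places with $\beta_v\ne0$. For $x\in\tilde G_S$ this gives
$$\int_{\prod\bar N_{\beta_v}}F_m(\bar\nu x)\psi_m(\bar\nu)^{-1}d\bar\nu=H^P(C;m)\,F_m(t^S(C)x).$$

**Moving to $S$.** The element $t(C)=t^S(C)t_S(C)$ is a product of rational elements of root groups. So it lies in the lift of $G(k)$, and hence in that of $T(k)$. Conjugation by $t(C)$ preserves the measure on $[\bar U_M]$, and $\psi_m(t(C)ut(C)^{-1})=\psi_{m(C)}(u)$. Therefore
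$$F_m(t^S(C)x)=F_{m(C)}(t_S(C)^{-1}x)=|C|^{-s}f_{m(C)}(t_S(C)^{-1}x)\|x\|^s.\tag{9}$$
Put $x=\bar\nu g$, integrate over $\bar\nu\in\bar N(k_S)$ against $\psi_m^{-1}$, and sum over $C$. ∎

## 6. Proof of Theorem C

**Realization.** Choose $\xi\in C_c^\infty(\bar N(k_S))$ with $\int\xi\psi_m^{-1}=1$. Define
$$f_s(\nu x\bar\nu\kappa)=\phi(x)\,\xi(\bar\nu)\,\|\bar\nu\|^{-s}\tag{10}$$
for $\nu\in N(\mathbb A)$, $x\in\tilde M(\mathbb A)$, $\bar\nu\in\bar N(k_S)$ and $\kappa\in K^S$. Put $f_s=0$ off this open set. Then $f_s$ is well defined, smooth and bounded. For $g=1$, the integral (4) equals $\phi_{m(C)}(t_S(C)^{-1})$. Theorem A gives absolute convergence and
$$E_m(f_s,s,1)=D(s,\phi;m).\tag{11}$$
This step uses only that $\phi$ is smooth, bounded, genuine, left $M(k)$-invariant and right $K^S\cap\tilde M(\mathbb A)$-invariant.

**Continuation.** We use two standard results.

(i) An Eisenstein series on a cover continues meromorphically if it is attached to a cuspidal section that is independent of $s$ and finite under the maximal compact subgroup [MW, IV.1.8].

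(ii) Let $\pi_\infty$ be the space of smooth vectors of an irreducible unitary representation of $\tilde M(k_\infty)$. Its continuous $\psi_m$-Whittaker functionals form a finite-dimensional space. Let $\Lambda$ be such a functional, and let $R:\tilde G(k_\infty)\to\pi_\infty$ be smooth with $R(\nu xg)=\pi_\infty(x)R(g)$. The Jacquet integral
$$\mathcal J_s(\Lambda,R)=\int_{\bar N(k_\infty)}\Lambda(R(\bar\nu))\|\bar\nu\|^s\psi_m(\bar\nu)^{-1}d\bar\nu$$
converges and is continuous in $R$ for large $\operatorname{Re}s_i$, and it extends to an entire function of $s$. See [Wa, Chapter 15], where finite covers are allowed.

Over a function field, $\|\bar\nu\|^{-s}$ is locally constant in $\bar\nu$. So (10) is a finite combination of sections as in (i), with entire coefficients. Then (11) finishes the proof.

Over a number field, write the representation as $\pi_\infty\otimes\pi_{\rm fin}$. By linearity we may fix the finite component of $\phi$. Write $\phi^e$ for the form with that finite component and archimedean component $e\in\pi_\infty$. As in (9),
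$$\Lambda_C(e):=\phi^e_{m(C)}(t_S(C)^{-1})=\phi^e_m(t^S(C)).$$
The second expression shows that $\Lambda_C$ is a continuous $\psi_m$-Whittaker functional on $\pi_\infty$.

Choose a basis $\Lambda_1,\dots,\Lambda_p$ of these functionals, and vectors $e_j$ with $\Lambda_i(e_j)=\delta_{ij}$. Then $\Lambda_C=\sum_j\Lambda_C(e_j)\Lambda_j$. It therefore suffices to continue the series $D_j(s)=D(s,\phi^{e_j};m)$.

For $R$ as in (ii) define
$$f_s^R(g_\infty\nu x\bar\nu\kappa)=\phi^{R(g_\infty)}(x)\,\xi_{\rm fin}(\bar\nu)\,\|\bar\nu\|^{-s}.$$
Here $\nu,x,\bar\nu,\kappa$ and $\xi_{\rm fin}$ are as in (10), but at the finite places only. Theorem A gives
$$E_m(f_s^R,s,1)=\sum_jD_j(s)\,\mathcal J_s(\Lambda_j,R).\tag{12}$$
If $R$ is $K_\infty$-finite, the left side continues meromorphically by (i).

Fix $s_0$ with large real parts. Sections supported in the open cell, with values along $\bar N(k_\infty)$ proportional to $e_i$, give $R_1,\dots,R_p$ with $\mathcal J_{s_0}(\Lambda_j,R_i)=\delta_{ij}$. By density and continuity, there are $K_\infty$-finite $R_i$ for which this matrix is still invertible. Its determinant is then a nonzero entire function of $s$. Cramer's rule applied to (12) continues every $D_j$. ∎

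## 7. Proof of Theorem B

Put $K_T^S=K^S\cap\tilde T(\mathbb A)$. Since $\mathfrak o$ is principal,
$$\tilde T(\mathbb A)=T(k)\,\tilde T_SK_T^S,\qquad T(k)\cap\tilde T_SK_T^S=\{t(A):A\in(\mathfrak o^\times)^r\}.\tag{13}$$
Since $G$ is simply connected, every element of $\tilde T_S$ is uniquely of the form $\zeta t_S(C)^{-1}$.

**(a)** The group $k_S^\times/k_S^{\times n}$ is finite, so (13) and the Iwasawa decomposition show that $f$ is bounded. Thus Theorem A applies, and (4) converges for all $C\in(k_S^\times)^r$. Here $f_{m(C)}=f$, since $\bar U_M$ is trivial.

For $A\in(\mathfrak o^\times)^r$ and $x\in\tilde G_S$,
$$f(t_S(A)^{-1}x)=f(t(A)^{-1}x\,t^S(A))=f(x).$$
By hypothesis the same invariance holds for $A\in(k_S^{\times n})^r$, and hence for all $A\in\Omega^r$. By (1),
$$t_S(AC)^{-1}=\{A,C\}_S\,t_S(A)^{-1}t_S(C)^{-1}.\tag{14}$$
So $\Psi(AC)=\{A,C\}_S\Psi(C)$, as required.

**(b)** Given $\Psi\in\mathcal M$, define $\phi$ on $\tilde T_SK_T^S$ by
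$$\phi(\zeta t_S(C)^{-1}\kappa)=\zeta\Psi(C).$$
By (14), $\phi$ is left invariant under $t_S(\Omega^r)$. Hence it is left invariant under $t(A)$ for $A\in(\mathfrak o^\times)^r$. By (13) it extends to a smooth bounded genuine function on $T(k)\backslash\tilde T(\mathbb A)/K_T^S$, invariant under $t_S((k_S^{\times n})^r)$. Now (10) and (11) give
$$E_m(f_s,s,1)=D(s,\phi;m)=Z(s;m,\Psi).$$

**(c)** Fix $v\in S$. The quotient $T(k)\,t_v((k_v^{\times n})^r)\backslash\tilde T(\mathbb A)$ is compact, so its genuine $L^2$-space is a Hilbert sum of irreducible representations. These are cuspidal, since $T$ has no proper parabolic subgroups.

By (13), the vectors fixed by $K_T^S$ and $t_S((k_S^{\times n})^r)$ form a finite-dimensional space of smooth functions. So the function $\phi$ of (b) is a finite sum of vectors to which Theorem C applies. ∎
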